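\documentclass{amsbook}
\usepackage{amsmath,amssymb}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{rk}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fX}{\mathfrak X}
\newcommand{\at}{a_{\mathsf{tilt}}}
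\newcommand{\core}{\mathsf{core}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\ep}{\varepsilon}

\title{Symmetry of Completed Green Rings\\ and the Growth of Tilting Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group and $k$ a field of characteristic $p$. We prove that Benson's Banach algebra completion of the representation ring of $kG$ is symmetric. For every representation ideal, we show that the gamma invariant of a module is a sum of roots of unity of order dividing twice a power of $p$. Its possible values below two are exactly $0$, $1$ and the numbers $2\cos(\pi/p^m)$, $m\ge1$. This proves a conjecture of Benson and answers several of his questions.

The main ingredient is that the dimensions of the indecomposable tilting modules for a reductive group grow subexponentially with the highest weight.
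\end{abstract}

\maketitle

\chapter*{Preface}

This paper is about the numbers that arise as growth rates in the decomposition of tensor powers of a modular representation, and about the species of the representation ring that compute them.

Let $G$ be a finite group, or a finite group scheme, over a field $k$ of characteristic $p>0$. Write $a(G)$ for the representation ring, and $\hat a(G)$ for the completion of $\bC\otimes a(G)$ in the $\ell^1$ norm which weights each indecomposable module by its dimension. Duality makes $\hat a(G)$ a Banach $*$-algebra. A \emph{representation ideal} $\fX$ is a proper collection of indecomposables whose direct sums are closed under tensoring with arbitrary modules. Discarding the summands in $\fX$ from a module $M$ leaves $\core_\fX(M)$, and the \emph{gamma invariant} is
\[ \gamma_\fX(M)=\lim_{n\to\infty}\sqrt[n]{\dim\core_\fX(M^{\otimes n})}. \]
It was introduced by Benson and Symonds~\cite{BS} for the ideal of projectives, and by Benson~\cite{B} in general.

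A \emph{species} is a ring homomorphism $s\colon a(G)\to\bC$. It is \emph{dimension bounded} if $|s(M)|\le\dim M$ for all modules $M$, and \emph{$\fX$-core bounded} if $|s(M)|\le\dim\core_\fX(M)$. We call it \emph{positive} if $s(M)\ge0$ for all $M$. The central results of~\cite{B} say that $\gamma_\fX(M)$ is the maximum of $|s(M)|$ over the $\fX$-core bounded species, and that the dimension bounded species detect nilpotence. We sharpen these results by describing the values of such species.

\begin{theorem*}
Let $s$ be a dimension bounded species of $a(G)$, and $M$ a module of dimension $d$.
\begin{enumerate}
\item There are complex numbers $t_1,\dots,t_d$ of modulus one with $s(M)=\sum t_i$ and $s(M^*)=\sum\bar t_i$. In particular, $\hat a(G)$ is a symmetric Banach $*$-algebra.
\item If $s$ is positive, the $t_i$ may be taken to be $2q$th roots of unity for some power $q$ of $p$.
\end{enumerate}
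\end{theorem*}

\begin{theorem*}
For every representation ideal $\fX$ and every module $M$, the following hold.
\begin{enumerate}\setcounter{enumi}{2}
\item $\gamma_\fX(M)$ is the maximum of $s(M)$ over the positive $\fX$-core bounded species.
\item $\gamma_\fX(M\otimes M^*)=\gamma_\fX(M)^2$.
\item $\gamma_\fX(M)$ lies in $\bZ[2\cos(\pi/q)]$ for some power $q$ of $p$, and none of its Galois conjugates exceeds it in absolute value.
\item If $\gamma_\fX(M)<2$ then $\gamma_\fX(M)$ is $0$, $1$, or $2\cos(\pi/p^m)$ with $m\ge1$.
\item $\gamma_\fX(M)$ is also the exponential growth rate of the number of indecomposable summands of $M^{\otimes n}$ outside $\fX$.
\end{enumerate}
\end{theorem*}

Part (i) is Theorem~\ref{th:symm}, part (ii) follows from Proposition~\ref{pr:roots}, and parts (iii)--(vii) are proved in Section~\ref{se:gamma}. The list in (vi) is exact, since the natural module for $SL(2,p^m)$ has gamma invariant $2\cos(\pi/p^m)$ with respect to the projectives \cite[\S5.8]{B}.

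Part (vi) proves the conjecture in \cite[\S5.8]{B}, including the stronger form suggested there. Parts (i) and (iv)--(vi) answer the first four questions of \cite[\S5.15]{B} affirmatively. Those about $\gamma$ were asked only for the ideal of projectives. We also settle the question on $\fX$-endotrivial modules in \cite[\S4.4]{B}. None of this is a formal consequence of Benson's axioms for a representation ring, as (iv) fails in one of his abstract examples \cite[\S1.7]{B}.

The closest earlier result is due to Coulembier, Etingof and Ostrik~\cite{CEO}. Over an algebraically closed field, they showed that the growth rate of the \emph{number} of summands of dimension prime to $p$ is a species with values in $\bZ[2\cos(\pi/p)]$. By (vii), their invariant is $\gamma_\fX$ for the maximal ideal $\fX$. The case $\fX=\varnothing$ of (vii) is a theorem of Coulembier, Ostrik and Tubbenhauer~\cite{COT}. For the ideal of projectives, $\gamma$ has been computed for particular families of modules, for instance in~\cite{KL}. The route to algebraic integrality proposed in~\cite{B,BS} went through linear recurrences for the core dimensions, and Meng~\cite{M} has shown that these need not exist. The numbers in (vi) also occur as dimensions in the higher Verlinde categories~\cite{BEO,CF}, which we shall not need.

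Our method is to regard $M$ as a homomorphism $G\to GL(M)$, and to pull $s$ back to the ring of tilting modules for $GL(M)$. Dimension boundedness is a strong condition there because of the following, which is Theorem~\ref{th:growth}.

\begin{theorem*}
Let $H$ be a connected reductive group over an algebraically closed field of characteristic $p$. For each $\ep>0$ there is a constant $C$ such that the indecomposable tilting modules satisfy $\dim T(\lambda)\le Ce^{\ep\|\lambda\|}$.
\end{theorem*}

It follows that, for fixed $p$ and a bounded number of rows, decomposition numbers of symmetric groups grow subexponentially. The billiards conjecture of Lusztig and Williamson~\cite{LW} predicted exponential growth with three rows. Jensen~\cite{J} found that the conjecture needs a correction, after which it no longer makes that prediction. The theorem shows that exponential growth cannot occur.

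In Chapter~\ref{ch:species} we use a positive species to attach a Poincar\'e polynomial to each complex of tilting modules. The growth theorem is proved in Chapter~\ref{ch:growth} by Noetherian induction over positive species. Chapter~\ref{ch:finite} returns to finite groups.\bigskip

{\sc Notation.} Modules are finite dimensional, and rational if the group is algebraic. We write $\chi_N$ for the formal character of $N$, $\sigma_j$ for the $j$th elementary symmetric function, and $\Sigma_n$ for the symmetric group. If $q$ is a power of $p$ then $V^{(q)}$ is the Frobenius twist whose weights are $q$ times those of $V$. Complexes are graded cohomologically, so $k[-1]$ lies in degree one.

\chapter{Species and tilting complexes}\label{ch:species}

\section{Tilting modules}

In this chapter and the next, $k$ is algebraically closed. Let $V$ have dimension $d\ge1$. The \emph{tilting modules} for $GL(V)$ are the summands of direct sums of tensor products of the $\Lambda^jV$ and $\det^{-1}$; for the polynomial ones, $\det^{-1}$ is not needed. They form a category $\cT(V)$ closed under duals, whose split Grothendieck ring we denote by $\at(V)$. We use the following standard facts; see \cite{D,R} and \cite[Chapter~E]{Ja}.

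\begin{itemize}
\item[(T1)] The indecomposable tilting modules $T(\lambda)$ are indexed by their highest weights, which occur with multiplicity one. They are defined over $\bF_p$. The formal character identifies $\at(V)$ with the Noetherian ring $\bZ[x_1^{\pm1},\dots,x_d^{\pm1}]^{\Sigma_d}$.
\item[(T2)] The symmetric monoidal functor from the bounded homotopy category $K^b(\cT(V))$ to the bounded derived category of $GL(V)$-modules is an equivalence. It restricts to an equivalence for polynomial modules of a given degree. So every module has a \emph{tilting complex}, functorial up to homotopy.
\item[(T3)] For each power $q$ of $p$, the Steinberg module $\St_q$ is tilting, with character $\prod_{i<j}(x_i^q-x_j^q)/(x_i-x_j)$. For any module $N$, the module $N\otimes\St_q$ is tilting when $q$ is large (by the tensor identity and Kempf vanishing).
\item[(T4)] The algebra $k\Sigma_n$ surjects onto the endomorphism ring of $V^{\otimes n}$~\cite{DP}. So if $e_n\in k\Sigma_n$ is a primitive idempotent of augmentation one, then $e_nV^{\otimes n}\cong T(n,0,\dots,0)$.
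\item[(T5)] If $d\ge m$, the category of polynomial modules of degree $m$ has global dimension at most $2m$ (Totaro~\cite{T}).
\end{itemize}

A complex over a Krull--Schmidt category with finite dimensional Hom spaces is \emph{minimal} if its differentials lie in the radical. Every complex $Z$, bounded or not, is the direct sum of a contractible complex and a minimal complex $Z_{\min}$. The homotopy type of $Z$ determines $Z_{\min}$ up to isomorphism.

\begin{lemma}\label{le:amp}
The module $\Lambda^jV^{(q)}$ has a tilting complex concentrated in degrees between $-2jq$ and $2jq$.
\end{lemma}
\begin{proof}
First let $d\ge jq$, and let $C$ be the minimal tilting complex of $N=\Lambda^jV^{(q)}$. If $C^n$ is its last non-zero term, then $C^n[-n]\to C$ is not null-homotopic. So $\Ext^n(C^n,N)\ne0$, and $n\le2jq$ by (T5). The first term is treated dually.

For smaller $d$, apply this to $V\oplus V'$ and take fixed points of the centre of $GL(V')$. On polynomial modules this functor is exact, commutes with tensor products, exterior powers and twists, and sends $V\oplus V'$ to $V$.
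\end{proof}

Let $\ell\ne p$ be a prime. The cyclic permutation decomposes $U^{\otimes\ell}$ into eigenspaces $U_\xi$, indexed by the $\ell$th roots of unity $\xi\in k$. Counting orbits on a basis of weight vectors gives
\begin{equation}\label{eq:adams}
\chi_{U_1}(x)-\chi_{U_\xi}(x)=\chi_U(x^\ell)\qquad(\xi\ne1).
\end{equation}
The difference $[U_1]-[U_\xi]$ is the Adams operation $\psi^\ell[U]$ of~\cite{B84}.

\begin{defn}
By (T1), a species $s\colon\at(V)\to\bC$ has the form $s(T)=\chi_T(t)$, with $t=(t_1,\dots,t_d)\in(\bC^\times)^d$ unique up to order. The $t_i$ are the \emph{eigenvalues} of $s$, and $r(s)=\max_i|t_i|$ is its \emph{radius}. The terms \emph{positive} and \emph{dimension bounded} refer to the values of $s$ on tilting modules.
\end{defn}

\begin{eg}
Let $p=2$, and let $V$ be the module $\Omega(k)$ for the Klein four group. The species of \cite[\S5.9]{B} sending $\Omega^m(k)$ to $z^m$, with $z>0$, pulls back to a positive species of $\at(V)$ with eigenvalues $z$ and $\pm\sqrt{-1/z}$. It vanishes on $\St_q$ for all $q>1$. So neither positivity nor the size of the Steinberg modules forces the eigenvalues to have modulus one.
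\end{eg}

\section{Splitting objects}

Fix a positive species $s$ of $\at(V)$, with eigenvalues $t$. Let $\cN$ consist of the morphisms $f$ of $\cT(V)$ for which there is no factorisation $1_Z=h\circ(f\otimes Y)\circ g$ with $Y$ tilting, $Z$ indecomposable tilting and $s(Z)>0$. Endomorphism rings of indecomposables are local, so $\cN$ is closed under addition, and is a tensor ideal. Compare~\cite{CEO2}, where tensor ideals of morphisms are studied through the objects they annihilate.

Set $\cT_s=\cT(V)/\cN$. This is a rigid symmetric monoidal Krull--Schmidt category. Its indecomposables are the $T(\lambda)$ with $s(T(\lambda))>0$, and they remain pairwise non-isomorphic. Thus $s$ is defined on objects of $\cT_s$, and tensor products of non-zero objects are non-zero. Minimal complexes over $\cT(V)$ stay minimal over $\cT_s$. We write $\langle R\rangle$ for the full subcategory of summands of objects $R\otimes Y$ of $\cT_s$.

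\begin{defn}
A complex over $\cT_s$ is \emph{split} if its minimal complex has zero differential. The terms of the minimal complex are then its \emph{cohomology objects} $H^i$. An object $R$ \emph{splits} a complex $M$ if $R\ne0$ and $M\otimes R$ is split. It splits a $GL(V)$-module if it splits the tilting complex.
\end{defn}

Summands and tensor products of bounded split complexes are split. Splitting objects were used in \cite{BEO,C} to construct abelian envelopes. We produce them by a form of Cramer's rule, measuring rank with antisymmetrisers as is done for objects in~\cite{CEO}.

\begin{prop}\label{pr:split}
Any finite collection of bounded complexes over $\cT_s$ is split by some object.
\end{prop}
\begin{proof}
We show that for every $f\colon A\to B$ in $\cT_s$ there are $R\ne0$ and $g$ with
\begin{equation}\label{eq:regular}
f\otimes R=(f\otimes R)\,g\,(f\otimes R).
\end{equation}
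This suffices. Indeed, tensor together the objects $R$ for all the differentials. The property $f=fgf$ passes to the differentials of a direct summand, and a radical morphism with this property is zero.

Put $\omega_a=\sum_{\pi\in\Sigma_a}\mathrm{sgn}(\pi)\,\pi\circ f^{\otimes a}$. Then $\omega_0\ne0$, and $\omega_a=0$ for $a>\dim B$. Choose $a$ with $\omega_a\ne0$ and $\omega_{a+1}=0$ in $\cT_s$. Regard $\omega_a$ as a morphism $u\colon k\to W=B^{\otimes a}\otimes(A^{\otimes a})^*$. Since $u\notin\cN$, the identity of some $R\ne0$ factors through $(u\otimes Y)\circ\alpha$ for some $\alpha\colon R\to Y$. This composite equals $(W\otimes\alpha)\circ(u\otimes R)$, so $u\otimes R$ has a left inverse $\phi\colon W\otimes R\to R$.

For $h\colon A^{\otimes a}\otimes Y\to B^{\otimes a}\otimes Y'$, let $\Phi(h)$ be the composite
\[ Y\otimes R\longrightarrow Y'\otimes W\otimes R\xrightarrow{Y'\otimes\phi}Y'\otimes R, \]
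where the first map comes from $h$ by adjunction. Then $\Phi$ is linear, and natural in $Y$ and $Y'$.

Apply $\Phi$ to $\omega_{a+1}=0$. The permutations fixing $a+1$ contribute $\Phi(\omega_a\otimes f)=f\otimes R$. For any other permutation $\pi$, the last input and the last output belong to different copies of $f$. So $\pi\circ f^{\otimes(a+1)}=(1\otimes f)h_\pi(1\otimes f)$ for some $h_\pi\colon A^{\otimes a}\otimes B\to B^{\otimes a}\otimes A$, and $\pi$ contributes $\pm(f\otimes R)\Phi(h_\pi)(f\otimes R)$. Summing gives \eqref{eq:regular}.
\end{proof}

\section{Poincar\'e polynomials}

For any complex $Z$ over $\cT_s$, set $\beta_i(Z)=s(Z^i_{\min})$. The object $Z_{\min}^i$ is the $i$th cohomology of $Z$ in the semisimple quotient of $\cT_s$ by its radical. So $\beta_i$ is a homotopy invariant, and is subadditive on degreewise split short exact sequences.

\begin{defn}
Let $M$ be a bounded complex over $\cT_s$, and let $R$ split $M$. The \emph{Poincar\'e polynomial} of $M$ is
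\[ P^s_M(v)=\frac1{s(R)}\sum_i\beta_i(M\otimes R)\,v^i. \]
For a $GL(V)$-module $N$, we define $P^s_N$ using its tilting complex.
\end{defn}

Comparing two choices $R$ and $R'$ with $R\otimes R'$ shows that $P^s_M$ is independent of $R$. If $R$ splits $M$, so does every non-zero object of $\langle R\rangle$. If $R$ also splits $M'$, then the cohomology of $M'\otimes R$ lies in $\langle R\rangle$, so $R$ splits $M\otimes M'$ and $P^s_{M\otimes M'}=P^s_MP^s_{M'}$. Clearly $P^s$ is additive on direct sums. Taking Euler characteristics gives
\begin{equation}\label{eq:euler}
P^s_N(-1)=\chi_N(t).
\end{equation}

\begin{theorem}\label{th:monomial}
Let $X$ be a $GL(V)$-module with weights $\mu_1,\dots,\mu_D$. There are $m_i\in\bQ$ and $c_i\in\bC$, with $|c_i|=|t^{\mu_i}|$, such that for every tilting $GL(X)$-module $U$, restricted to $GL(V)$, we have
\[ P^s_U(v)=\chi_U(c_1v^{m_1},\dots,c_Dv^{m_D}). \]
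If $X=V^{(q)}$ then $|m_i|\le2q$ for all $i$.
\end{theorem}
\begin{proof}
The assignment $U\mapsto P^s_U$ is a ring homomorphism $\at(X)\to\bR[v^{\pm1}]$. By Puiseux's theorem, it is evaluation at non-zero elements $x_1,\dots,x_D$ of $\bC((z))$, where $z^e=v$ for some $e\ge1$.

We claim that for a prime $\ell\ne p$ and an integer $i$ not divisible by $\ell$, the coefficient of $v^i$ in $P^s_{U_\xi}$ is independent of $\xi$. Let $M$ be the tilting complex of $U$ over $GL(V)$, let $R$ split $M$, and write $H^j=H^j(M\otimes R)$. The complex $M^{\otimes\ell}\otimes R^{\otimes\ell}\cong(M\otimes R)^{\otimes\ell}$ is split, and its $i$th cohomology is
\[ \bigoplus_{i_1+\dots+i_\ell=i}H^{i_1}\otimes\dots\otimes H^{i_\ell}. \]
After applying any functor $\Hom(Y,-)$, the summand indexed by $(i_1,\dots,i_\ell)$ consists exactly of the classes of cycles of pure multidegree $(i_1,\dots,i_\ell)$. So the cyclic permutation of $M^{\otimes\ell}$, tensored with the identity of $R^{\otimes\ell}$, permutes these summands by rotating the indices. Since $\ell\nmid i$, it permutes them freely, and its eigenspaces in degree $i$ are isomorphic. The $\xi$-eigenspace of $M^{\otimes\ell}$ is a tilting complex for $U_\xi$, so the claim follows.

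By \eqref{eq:adams}, each $\sigma_j(x_1^\ell,\dots,x_D^\ell)$ therefore lies in $\bR[v^{\pm\ell}]$. Hence the automorphism $z\mapsto\zeta z$, with $\zeta$ of order $\ell$, permutes the $x_i^\ell$. Write $x_i=c_iz^{n_i}u_i$ with $u_i\in1+z\bC[[z]]$. Since $\ell$th roots in $1+z\bC[[z]]$ are unique, the automorphism permutes the $u_i$. If $\ell>D$ it must fix each of them, so that $u_i\in\bC[[z^\ell]]$. As $\ell$ can be arbitrarily large, $u_i=1$. Put $m_i=n_i/e$. Specialising $z$ to an $e$th root of $-1$ and using \eqref{eq:euler}, we find that $|c_i|=|t^{\mu_i}|$ after reordering.

Finally, let $X=V^{(q)}$. If the largest exponent $m$ occurs exactly $j$ times, then $v^{jm}$ has non-zero coefficient in $P^s_{\Lambda^jX}$. So $m\le2q$ by Lemma~\ref{le:amp}. The smallest exponent is bounded in the same way.
\end{proof}

\begin{cor}\label{co:monomial}\
\begin{enumerate}
\item The formula $s_X(U)=P^s_U(1)$ defines a positive species of $\at(X)$, with eigenvalues $c_i$ and radius $\max_i|t^{\mu_i}|$.
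\item If $b^{-1}\le w\le b$ then $P^s_{\Lambda^jV^{(q)}}(w)\le\bigl(d\,(r(s)b^2)^q\bigr)^j$.\qed
\end{enumerate}
\end{cor}

\section{Rank functions}

The following is a multiplicative version of a notion of Chuang and Lazarev~\cite{CL}. Unlike them, we do not require invariance under shifts.

\begin{defn}
A \emph{rank function} for $GL(X)$ is a homotopy invariant function $\rho$ from bounded complexes over $\cT(X)$ to $\bR_{\ge0}$, with $\rho(k)=1$, which is additive on direct sums, multiplicative on tensor products, and subadditive on degreewise split short exact sequences. Its \emph{twist} is $w=\rho(k[-1])>0$.
\end{defn}

The restriction of $\rho$ to $\cT(X)$ is a positive species. The next lemma shows that Frobenius twists detect its radius, up to a factor that does not depend on $\dim X$.

\begin{lemma}\label{le:lower}
Let $\dim X=D$, and let $\rho$ be a rank function for $GL(X)$ with species $s$ and twist $w$, where $b^{-1}\le w\le b$. Put $K=2^{D+2}b$. For each power $q$ of $p$ there is an $i$, $1\le i\le D$, such that the tilting complex $C$ of $\Lambda^iX^{(q)}$ satisfies
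\[ \rho(C)^{1/i}\ge\tfrac12K^{-D}\bigl(r(s)b^{-2}\bigr)^q. \]
\end{lemma}
\begin{proof}
Let $Y$ be a bounded complex over $\cT(X)$. Rotating the triangles $Y^{\ge m}\to Y\to Y^{<m}$ and $Y^{>m}\to Y^{\ge m}\to Y^m[-m]$ of brutal truncations gives
\[ s(Y^m)w^m\le\rho(Y)+\rho(Y^{<m}[-1])+\rho(Y^{>m}[1])\le\rho(Y)+b\sum_{l\ne m}s(Y^l)w^l. \]
Given a complex $C$ with $P^s_C=\sum h_lv^l$, choose $U$ splitting $C$. Take $Y$ to be the minimal complex of $C\otimes U$ over $\cT(X)$, and divide by $s(U)$. We obtain
\begin{equation}\label{eq:dominate}
\rho(C)\ge h_mw^m-b\sum_{l\ne m}h_lw^l.
\end{equation}

Now take $c_a$ and $m_a$ from Theorem~\ref{th:monomial} for the $GL(X)$-module $X^{(q)}$. Order them so that the numbers $y_a=|c_a|w^{m_a}$ are non-increasing. Then $y_1\ge(r(s)b^{-2})^q$. Let $i$ be the first index with $y_{i+1}\le y_i/K$, or $i=D$ if there is none. The product $y=y_1\cdots y_i$ is at least $(y_1K^{-D})^i$.

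For this $i$ we have $P^s_C(v)=\sigma_i(c_1v^{m_1},\dots,c_Dv^{m_D})$. At $v=w$, one term of this sum has modulus $y$, and the moduli of the others add up to at most $2^Dy/K=y/4b$. So with $m=m_1+\dots+m_i$ we have $h_mw^m\ge3y/4$ and $\sum_{l\ne m}h_lw^l\le y/4b$. By \eqref{eq:dominate}, $\rho(C)\ge y/2$.
\end{proof}

\section{A Perron--Frobenius lemma}

We obtain positive species and rank functions from the following variant of Strassen's spectral theorem~\cite{S}.

\begin{lemma}\label{le:PF}
Let $S$ be a commutative semiring and $F\colon S\to\bR_{\ge0}$ an additive map. Suppose that for each $x$ there is a constant $C_x$ with $F(xy)\le C_xF(y)$ for all $y$. Let $\Gamma\subseteq\bR^S$ be the closed convex cone generated by the functions $x\mapsto F(xy)$, $y\in S$, in the topology of pointwise convergence.

Then the semiring homomorphisms in $\Gamma$ form a compact set. If $x_0\in S$ and $0<\theta\le\limsup_nF(x_0^n)^{1/n}$, then one of them satisfies $\rho(x_0)\ge\theta$.
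\end{lemma}
\begin{proof}
Each $\varphi\in\Gamma$ is additive and satisfies $0\le\varphi(x)\le C_x\varphi(1)$. So $\Gamma_1=\{\varphi\in\Gamma\mid\varphi(1)=1\}$ is compact and convex, which gives the first statement. The commuting operators $(L_x\varphi)(y)=\varphi(xy)$ preserve $\Gamma$.

For $0<\theta'<\theta$, put $\varphi_N=\sum_{n<N}\theta'^{-n}L_{x_0}^nF$. Then $\varphi_N(1)\to\infty$, and $L_{x_0}\varphi_N\ge\theta'(\varphi_N-F)$ pointwise. A cluster point $\varphi\in\Gamma_1$ of the $\varphi_N/\varphi_N(1)$ therefore satisfies $L_{x_0}\varphi\ge\theta'\varphi$. Letting $\theta'\to\theta$, we see that the closed convex cone $\{\varphi\in\Gamma\mid L_{x_0}\varphi\ge\theta\varphi\}$ is non-zero. It is invariant under all the $L_x$. By compactness and Zorn's lemma, it contains a minimal non-zero closed invariant convex cone $\Gamma'$.

Given $x$, the Schauder--Tychonoff theorem provides a fixed point of the map $\varphi\mapsto(\varphi+L_x\varphi)/(1+\varphi(x))$ on $\Gamma'\cap\Gamma_1$. This is an eigenvector of $L_x$. By minimality, all of $\Gamma'$ lies in the corresponding eigenspace. So any $\rho\in\Gamma'\cap\Gamma_1$ is a common eigenvector of the $L_x$, which says that $\rho(xy)=\rho(x)\rho(y)$.
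\end{proof}

\chapter{Growth of tilting modules}\label{ch:growth}

\section{The growth rate of a positive species}

\begin{defn}
Write $T_n=T(n,0,\dots,0)$. Since $T_{m+n}$ is a summand of $T_m\otimes T_n$, Fekete's lemma allows us to define, for a positive species $s$ of $\at(V)$,
\[ \theta(s)=\lim_{n\to\infty}s(T_n)^{1/n}=\inf_{n\ge1}s(T_n)^{1/n}. \]
\end{defn}

\begin{theorem}\label{th:theta}
Every positive species $s$ of $\at(V)$ satisfies $\theta(s)\le r(s)$.
\end{theorem}

The proof occupies this section and the next two. From a counterexample $s$ we construct a rank function whose species $s'$ vanishes on more modules and has $\theta(s')\ge\theta(s)$. By induction, $s'$ has large radius. Lemma~\ref{le:lower} compares that radius with the radius of $s$, up to a power of the twist. We remove this loss by applying the lemma to a high tensor power.

Suppose, then, that the theorem is false. The $T(\lambda)$ on which a positive species $s$ vanishes span an ideal $I(s)$ of the Noetherian ring $\at(V)$. Fix a counterexample $s$ with $I(s)$ maximal, and write $\theta=\theta(s)>r=r(s)$. We work in $\cT_s$.

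Choose a power $q_0$ of $p$ with $2dr^{q_0}<\theta^{q_0}$, and an object $R_0$ splitting all the modules $\Lambda^jV^{(q_0)}$.

\begin{lemma}\label{le:R0}\
\begin{enumerate}
\item No $T_m$ lies in $\langle R_0\rangle$.
\item Let $s'$ be a positive species with $s'(T)\le s(T)$ for all tilting modules $T$. If $r(s')\ge\theta$ then $s'(R_0)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The $T_m$ are non-zero in $\cT_s$, since $s(T_m)\ge\theta^m$. If one of them lies in $\langle R_0\rangle$ then so do all later ones, and these split $V^{(q_0)}$. By highest weights, $[T_{m+q_0}]$ has coefficient one in the Euler characteristic of the tilting complex of $V^{(q_0)}\otimes T_m$. So $T_{m+q_0}$ is a summand of a term of the minimal complex. By Corollary~\ref{co:monomial}\,(ii), for large $m$ we get
\[ s(T_{m+q_0})\le P^s_{V^{(q_0)}}(1)\,s(T_m)\le dr^{q_0}s(T_m). \]
Hence $\theta^{q_0}\le dr^{q_0}$, a contradiction.

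(ii) Suppose that $s'(R_0)>0$, and let $t'$ be the eigenvalues of $s'$. Note that $s'$ is defined on objects of $\cT_s$. For $N=\Lambda^jV^{(q_0)}$, evaluating $s'$ on the Euler characteristic of the minimal complex of $N^{\otimes m}\otimes R_0$ gives
\[ |\chi_N(t')|^ms'(R_0)\le P^s_N(1)^ms(R_0). \]
Letting $m\to\infty$, we obtain $|\sigma_j(t'^{q_0})|\le P^s_N(1)\le(dr^{q_0})^j$ for all $j$. The roots of a monic polynomial whose coefficients obey these bounds have modulus at most $2dr^{q_0}$. So $r(s')<\theta$.
\end{proof}

\section{Forgetting the cohomological degree}

We make the remaining choices in the following order. Put $b=s(R_0\otimes R_0^*)$. This is at least one, because $R_0$ is a summand of $R_0\otimes R_0^*\otimes R_0$. Choose $n$ with
\begin{equation}\label{eq:n}
(\theta/r)^n\ge2b^4.
\end{equation}
For $1\le j\le d$ let $X_j=(\Lambda^jV)^{\otimes n}$, of dimension $D_j$. Choose a power $q$ of $p$ with
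\begin{equation}\label{eq:q}
2^q>2D_j(2^{D_j+2}b)^{D_j}\qquad\text{for all }j.
\end{equation}
Let $C_{ij}$ be a tilting complex \emph{over $GL(X_j)$} for $\Lambda^iX_j^{(q)}$, for $1\le i\le D_j$.

The terms of $C_{ij}$ need not be tilting over $GL(V)$. To deal with this, choose $R_1$ splitting all the $GL(V)$-modules $\Lambda^iX_j$, and let $\cA$ be the full subcategory of $GL(V)$-modules split by $R_1$. It contains $\cT(V)$ and is closed under sums, summands and tensor products. So it contains the restriction of every tilting $GL(X_j)$-module.

\begin{defn}
For $U\in\cA$ with tilting complex $M_U$, and $Z\in\langle R_1\rangle$, set
\[ U*Z=\bigoplus_iH^i(M_U\otimes Z)\ \in\langle Z\rangle. \]
\end{defn}

Cohomology is an equivalence from the full subcategory of split complexes in $K^b(\cT_s)$ to the category of graded objects. So $*$ is a biadditive functor, and there are natural isomorphisms
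\begin{gather*}
(U\otimes U')*Z\cong U*(U'*Z),\\
U*(Z\otimes T)\cong(U*Z)\otimes T,\qquad T*Z\cong T\otimes Z
\end{gather*}
for $T$ tilting. Moreover $s(U*Z)=P^s_U(1)s(Z)$.

We extend $*$ to a bounded complex $Y$ over $\cA$ and an arbitrary complex $Z$ over $\langle R_1\rangle$, by applying it to the terms and taking the total complex. The displayed isomorphisms extend by naturality. In each variable, $*$ preserves homotopy equivalences and degreewise split exact sequences. It need not preserve quasi-isomorphisms in the first variable.

Finally, choose $R_2$ splitting all the complexes $C_{ij}*R_1$, and put
\[ R=R_0\otimes R_1\otimes R_2. \]

\begin{lemma}\label{le:upper}
Let $X=X_j$ and $C=C_{ij}$, and write $P^{s_X}_C(v)=\sum h_mv^m$, with $s_X$ as in Corollary~\ref{co:monomial}. Then $\beta_m(C*Z)\le h_ms(Z)$ for every object $Z\in\langle R\rangle$.
\end{lemma}
\begin{proof}
We may assume that $Z\ne0$. Apply Proposition~\ref{pr:split} to $s_X$. This gives a tilting $GL(X)$-module $U$ with $s_X(U)>0$, such that the minimal complex $C'$ of $C\otimes U$ over $\cT(X)$ satisfies $s_X(C'^m)=h_ms_X(U)$. Put $Z'=U*Z$, so that $s(Z')=s_X(U)s(Z)>0$. Then $C*Z'\simeq C'*Z$, and therefore
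\[ \beta_m(C*Z')\le s_X(C'^m)s(Z)=h_ms(Z'). \]
By the choice of $R_2$, both $C*Z$ and $C*Z'$ are split. Hence
\[ \beta_m(C*Z)s(Z')=\beta_m(C*(Z\otimes Z'))=\beta_m(C*Z')s(Z), \]
and the lemma follows.
\end{proof}

\section{The complete resolution}

We now use the complete resolution of $k$ relative to $R$, as in the theory of relative projectivity~\cite{CP}. Let $E=R\otimes R^*$, with coevaluation $\eta\colon k\to E$ and evaluation $\ep\colon E\to k$. For $Z\in\langle R\rangle$, the map $\eta\otimes Z$ is split injective and $\ep\otimes Z$ is split surjective. Let $\bE$ be the complex
\[ \cdots\to E^{\otimes2}\to E\xrightarrow{\eta\ep}E\to E^{\otimes2}\to\cdots, \]
with the right hand copy of $E$ in degree zero. The differentials on the left are the alternating sums of $\ep$ applied to each factor. Those on the right are the alternating sums of $\eta$ inserted in each position. The splittings of $R\otimes\ep$ and $R\otimes\eta$ contract the two augmented halves, so $\bE\otimes R$ is contractible.

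Let $S$ be the semiring of isomorphism classes of bounded complexes over $\cA$, and define the additive map
\[ F\colon S\to\bR_{\ge0},\qquad F(Y)=\beta_0(Y*\bE). \]

\begin{lemma}\label{le:F}\
\begin{enumerate}
\item Suppose that $\beta_i(Y*Z)\le h_is(Z)$ for all $i$ and all objects $Z\in\langle R\rangle$, with almost all $h_i$ zero. Then $F(Y\otimes Y')\le\sum_ih_iF(Y'[-i])$ for all $Y'\in S$.
\item For each $Y$ there is a constant $C_Y$ with $F(Y\otimes Y')\le C_YF(Y')$ for all $Y'$.
\item We have $F(T_m)\ge s(T_m)$ for all $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $W=(Y'*\bE)_{\min}$. Its terms lie in $\langle R\rangle$, and $(Y\otimes Y')*\bE\simeq Y*W$. Filter $W$ by brutal truncations. Only finitely many terms affect degree zero, and we get
\[ \beta_0(Y*W)\le\sum_i\beta_i(Y*W^{-i})\le\sum_ih_is(W^{-i})=\sum_ih_iF(Y'[-i]). \]

(ii) Let $J$ be the complex $E\xrightarrow{\ep}k$ in degrees $0$ and $1$. For $Z\in\langle R\rangle$, the complex $J\otimes Z$ is homotopy equivalent to a summand of $E\otimes Z$ in degree zero. Since $E\otimes(Y'*\bE)$ is contractible, part (i) gives
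\[ F(Y'[-1])=F(J\otimes Y')\le s(E)F(Y'). \]
The complex $k\xrightarrow{\eta}E$ in degrees $-1$ and $0$ similarly gives $F(Y'[1])\le s(E)F(Y')$. For general $Y$, apply (i) with $h_i=P^s_{Y^i}(1)$, and then use these two bounds.

(iii) Put $T=T_m$, and write $T\otimes\bE=W\oplus W'$ with $W$ minimal and $W'$ contractible. The map $\eta_T=T\otimes\eta\colon T\to W^0\oplus W'^0$ is a cycle, so its component in $W'^0$ is a boundary. Its component in $W^0$ therefore has the form $\eta_T(1-\ep_Tg)$, where $g\colon T\to T\otimes E$ and $\ep_T=T\otimes\ep$.

Now $T$ is indecomposable, and is not in $\langle R\rangle$ by Lemma~\ref{le:R0}\,(i). So $\ep_Tg$ is not invertible, and $1-\ep_Tg$ is. Hence $T\to W^0$ becomes split injective after tensoring with $R$. It follows that $s(T)\le s(W^0)=F(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:theta}]
By Lemma~\ref{le:F}\,(ii), we may apply Lemma~\ref{le:PF} to $F$. By part (iii), we have $F(T_N^{\otimes l})\ge F(T_{Nl})\ge\theta^{Nl}$. So $\Gamma$ contains a homomorphism whose value on $T_N$ is at least $\theta^N$. Its value on $T_m$ is then at least $\theta^m$ whenever $m$ divides $N$. By compactness, $\Gamma$ contains a homomorphism $\rho$ with $\rho(T_m)\ge\theta^m$ for all $m$.

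Any linear inequality satisfied by all the functions $F(-\otimes Y')$ is satisfied by $\rho$. Thus $\rho$ is homotopy invariant, it is subadditive on degreewise split exact sequences, and $\rho(R)=0$. Writing $w=\rho(k[-1])$, we also have
\begin{equation}\label{eq:rho}
\rho(Y)\le\sum_ih_iw^i
\end{equation}
whenever $Y$ and the $h_i$ are as in Lemma~\ref{le:F}\,(i).

Let $s'$ be the restriction of $\rho$ to $\cT(V)$, with eigenvalues $t'$. By \eqref{eq:rho} we have $s'(T)\le s(T)$ for all tilting $T$. Since $s'(R)=0$, the ideal $I(s')$ strictly contains $I(s)$. By maximality, $s'$ is not a counterexample, and so
\[ r(s')\ge\theta(s')\ge\theta. \]

By Lemma~\ref{le:R0}\,(ii), $\rho$ vanishes on $E_0=R_0\otimes R_0^*$. So its values on the complexes $E_0\to k$ (in degrees $0,1$) and $k\to E_0$ (in degrees $-1,0$) are $w$ and $w^{-1}$. As $\langle R\rangle\subseteq\langle R_0\rangle$, we may apply \eqref{eq:rho} to both complexes with $h_0=s(E_0)=b$ and all other $h_i$ zero. Therefore
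\[ b^{-1}\le w\le b. \]
This bound was fixed before $n$ and $q$ were chosen.

Let $j$ be the number of eigenvalues of $s'$ of modulus $r(s')$, and put $X=X_j$, $D=D_j$ and $K=2^{D+2}b$. Restricting complexes from $GL(X)$ to $GL(V)$ makes $\rho$ a rank function for $GL(X)$, with twist $w$. Let $s''$ be its species, with eigenvalues $t''$. For a prime $\ell\ne p$, the eigenspaces of the cyclic permutation on $X^{\otimes\ell}$ are tilting for both groups. So \eqref{eq:adams} gives
\[ \sum_a(t''_a)^\ell=\chi_X(t'^\ell)=\sigma_j(t'^\ell)^n. \]
By the choice of $j$, the modulus of the right side is asymptotic to $r(s')^{jn\ell}$ as $\ell\to\infty$. Hence $r(s'')\ge\theta^{jn}$. By Lemma~\ref{le:lower}, for some $i$ we have
\[ \rho(C_{ij})^{1/i}\ge\tfrac12K^{-D}(\theta^{jn}b^{-2})^q. \]

On the other hand, $r(s_X)\le r^{jn}$ by Corollary~\ref{co:monomial}\,(i). Lemma~\ref{le:upper} and \eqref{eq:rho}, followed by Corollary~\ref{co:monomial}\,(ii) for $s_X$, give
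\[ \rho(C_{ij})^{1/i}\le P^{s_X}_{C_{ij}}(w)^{1/i}\le D(r^{jn}b^2)^q. \]
Comparing the two estimates and using \eqref{eq:n}, we get $2^q\le2DK^D$. This contradicts \eqref{eq:q}.
\end{proof}

\section{Dimensions}

The dimension function is a positive species of radius one. So by Theorem~\ref{th:theta} and (T4), every vector space $W$ satisfies
\begin{equation}\label{eq:subexp}
\dim e_nW^{\otimes n}\le e^{o(n)}\qquad(n\to\infty).
\end{equation}

\begin{theorem}\label{th:growth}
Let $H$ be a connected reductive group over $k$, and fix a norm on the real span of its weight lattice. For each $\ep>0$ there is a constant $C$ such that $\dim T(\lambda)\le Ce^{\ep\|\lambda\|}$ for all dominant weights $\lambda$.
\end{theorem}
\begin{proof}
The dominant weights are the lattice points of a rational polyhedral cone. Subdividing it into simplicial cones, we find dominant weights $\lambda_1,\dots,\lambda_l$ and a constant $C_0$ such that every dominant $\lambda$ equals $\sum n_i\lambda_i$, with integers $n_i\ge0$ and $\sum n_i\le C_0\|\lambda\|$. Tensor products of tilting modules are tilting \cite[Chapter~E]{Ja}. So $\bigotimes_ie_{n_i}T(\lambda_i)^{\otimes n_i}$ is tilting with highest weight $\lambda$, and has $T(\lambda)$ as a summand. Now apply \eqref{eq:subexp}.
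\end{proof}

\begin{cor}\label{co:summands}
The indecomposable summands of the $GL(V)$-module $V^{\otimes n}$ have dimension at most $e^{o(n)}$. The decomposition numbers of the Specht modules for $\Sigma_n$ with at most $d$ rows are at most $e^{o(n)}$. Both bounds depend only on $p$ and $d$.
\end{cor}
\begin{proof}
The summands are modules $T(\lambda)$ with $\lambda$ a partition of $n$. The decomposition numbers are the multiplicities in good filtrations of these summands~\cite{D}.
\end{proof}

\chapter{Representation rings of finite groups}\label{ch:finite}

\section{Symmetry}

\begin{prop}\label{pr:unitary}
The eigenvalues of a dimension bounded species $s$ of $\at(V)$ have modulus one.
\end{prop}
\begin{proof}
We have $|t_1\cdots t_d|=1$, because $|s(\det^{\pm1})|\le1$. So it is enough to rule out $|t_1|>1$.

The ordinary character of the projective module $k\Sigma_ne_n$ vanishes on $p$-singular elements. So by the Frobenius character formula, the character of $e_nW^{\otimes n}$ is a polynomial in the power sums of degree prime to $p$, and this polynomial is independent of $\dim W$. Taking $\dim W=1$ shows that its value is one when all these power sums equal one.

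Let $N$ be the $\mathbb G_m$-module with weights $1,\dots,p-1$, and consider the $GL(V)\times\mathbb G_m$-module
\[ W=\bigoplus_{j\text{ odd}}\Lambda^jV\ \oplus\bigoplus_{j>0\text{ even}}\Lambda^jV\otimes N. \]
Evaluate characters at $(y,\zeta)$, where $y_i=t_i/t_1$ and $\zeta\in\bC$ has order $p$. For $m$ prime to $p$, the $m$th power sum of the weights of $W$ has the value
\[ \sum_{j\ge1}(-1)^{j-1}\sigma_j(y^m)=1-\prod_i(1-y_i^m)=1. \]
So the character of $e_nW^{\otimes n}$ takes the value one.

This module is a direct sum of tilting $GL(V)$-modules $U_{a,c}$, of polynomial degree $a\ge n$ and $\mathbb G_m$-weight $c$. If $|t_1|>1$ we obtain
\[ 1=\Bigl|\sum_{a,c}t_1^{-a}\zeta^cs(U_{a,c})\Bigr|\le|t_1|^{-n}\dim e_nW^{\otimes n}. \]
For large $n$ this contradicts \eqref{eq:subexp}.
\end{proof}

From now on $k$ is any field of characteristic $p$, and $G$ is a finite group or finite group scheme over $k$. Let $M$ be a module of dimension $d\ge1$, and put $V=\bar k\otimes M$. The tilting modules have forms over $k$, which are unique by the Noether--Deuring theorem. So restriction along $G\to GL(M)$ gives a dimension preserving ring homomorphism $\at(V)\to a(G)$. It takes modules to modules, $V$ to $M$, and $V^*$ to $M^*$. The \emph{eigenvalues on $M$} of a species of $a(G)$ are those of its pullback.

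\begin{theorem}\label{th:symm}
Let $s$ be a dimension bounded species of $a(G)$. Then its eigenvalues on any module $M$ have modulus one, and $s(M^*)=\overline{s(M)}$. The Banach $*$-algebra $\hat a(G)$ is symmetric.
\end{theorem}
\begin{proof}
We have $s(M)=\sum t_i$ and $s(M^*)=\sum t_i^{-1}$, and Proposition~\ref{pr:unitary} applies. The identity $s(M^*)=\overline{s(M)}$ for all such $s$ and $M$ is equivalent to symmetry \cite[\S3.4]{B}.
\end{proof}

This adds the following to Benson's theorem on the radical.

\begin{cor}
The quotient of $\bC\otimes a(G)$ by its nil radical embeds as a dense $*$-subalgebra of the continuous functions on the structure space of $\hat a(G)$. In particular, if $\sum_ix_ix_i^*$ is nilpotent in $\bC\otimes a(G)$, then so is each $x_i$.
\end{cor}
\begin{proof}
By \cite[\S3.6]{B}, the kernel of the Gelfand transform on $\bC\otimes a(G)$ is the nil radical. By Theorem~\ref{th:symm}, the transform takes $*$ to complex conjugation. Density follows from the Stone--Weierstrass theorem.
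\end{proof}

\begin{rk}
We have not used the continuity of the Adams operations asserted in \cite[\S4.11]{B}. The inequality $\|\psi^n(x)\|\le\|x\|^n$ on which it rests fails for small multiples of the identity. However, Theorem~\ref{th:symm} does give a consequence drawn there. If $s$ is dimension bounded and $\ell\ne p$ is prime, then $s\circ\psi^\ell$ is dimension bounded, since $s(\psi^\ell[M])=\sum t_i^\ell$.
\end{rk}

\section{Positive species}

\begin{prop}\label{pr:roots}
Let $s$ be a positive dimension bounded species of $\at(V)$.
\begin{enumerate}
\item There is a power $q$ of $p$ such that $t_i^{2q}=1$ for all $i$.
\item Every Galois conjugate of $s(V)$ has absolute value at most $s(V)$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Choose $q$ so that every ratio $t_i/t_j$ which is a root of unity of $p$-power order has order dividing $q$. By (T3), no Steinberg character vanishes at $t^q$.

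Apply Theorem~\ref{th:monomial} to $X=V^{(q)}$. By Proposition~\ref{pr:unitary}, the eigenvalues $c=(c_1,\dots,c_d)$ of $s_X$ have modulus one. For each Steinberg module $\St$ of $GL(X)$, equation \eqref{eq:euler} gives $P^s_{\St}(-1)\ne0$, and so $s_X(\St)>0$. Given any $GL(X)$-module $N$, choose $\St$ with $N\otimes\St$ tilting. Then
\[ \chi_N(c)=s_X(N\otimes\St)/s_X(\St)\ge0. \]
Taking for $N$ the Weyl modules, we see that every irreducible character of the unitary group $U(d)$ is non-negative at $c$. So the value at $c$ of the character $|1+\mathrm{tr}|^{2n}$ is at least the multiplicity of the trivial character in it:
\[ \Bigl|1+\sum_ic_i\Bigr|^{2n}\ge\int_{U(d)}|1+\mathrm{tr}\,g|^{2n}\,dg. \]
Taking $2n$th roots and letting $n\to\infty$ gives $|1+\sum c_i|\ge1+d$. Hence every $c_i$ is one. Now $P^s_X(v)=\sum v^{m_i}$, so the $m_i$ are integers. Setting $v=-1$ in the polynomials $P^s_{\Lambda^jX}$ shows that the $t_i^q$ are the numbers $(-1)^{m_i}$.

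(ii) Let $T$ be tilting with $s(T)\ne0$. Since $T$ is a summand of $T\otimes T^*\otimes T$, and $s(T^*)=s(T)$, we have $s(T)\ge1$. Let $g$ be a Galois automorphism. By (i), $|g(s(T))|\le\dim T$. Therefore
\[ |g(s(T))|\le s(T)\dim T, \]
and this also holds when $s(T)=0$. Sum over the indecomposable summands of $V^{\otimes n}$ and use Corollary~\ref{co:summands}. We get $|g(s(V))|^n\le e^{o(n)}s(V)^n$, and the result follows on taking $n$th roots.
\end{proof}

\section{The gamma invariant}\label{se:gamma}

Let $\fX$ be any representation ideal of $a(G)$.

\begin{theorem}\label{th:gamma}
For every module $M$, the number $\gamma_\fX(M)$ is the maximum of $s(M)$ over the positive $\fX$-core bounded species. It lies in $\bZ[2\cos(\pi/q)]$ for some power $q$ of $p$, and it is at least the absolute value of each of its Galois conjugates. Moreover,
\[ \gamma_\fX(M\otimes M^*)=\gamma_\fX(M)^2. \]
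\end{theorem}
\begin{proof}
Every $\fX$-core bounded species satisfies $|s(M)|^n\le\dim\core_\fX(M^{\otimes n})$, and hence $|s(M)|\le\gamma_\fX(M)$.

Apply Lemma~\ref{le:PF} to the semiring of modules, with $F=\dim\core_\fX$. Since $F(xy)\le F(x)F(y)$, the homomorphisms in $\Gamma$ extend to positive $\fX$-core bounded species. Taking $x_0=k$ shows that there is at least one, which deals with the case $\gamma_\fX(M)=0$. Otherwise, taking $x_0=M$ gives one with $s(M)=\gamma_\fX(M)$.

By Proposition~\ref{pr:roots}, $s(M)$ is a real algebraic integer in the field of $2q$th roots of unity, and so lies in $\bZ[2\cos(\pi/q)]$. The same proposition bounds its conjugates. Finally, Theorem~\ref{th:symm} shows that every positive dimension bounded species satisfies $s(M\otimes M^*)=s(M)^2$.
\end{proof}

\begin{cor}
A module $M$ is $\fX$-endotrivial, meaning that $\core_\fX(M\otimes M^*)\cong k$, if and only if $\gamma_\fX(M)=1$.
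\end{cor}
\begin{proof}
If $M$ is $\fX$-endotrivial then $\gamma_\fX(M)^2=\gamma_\fX(M\otimes M^*)=1$. The converse is proved in \cite[\S1.7]{B}.
\end{proof}

\begin{theorem}
If $\gamma_\fX(M)<2$ then $\gamma_\fX(M)$ is $0$, $1$, or $2\cos(\pi/p^m)$ for some $m\ge1$.
\end{theorem}
\begin{proof}
Put $\gamma=\gamma_\fX(M)$. A non-zero algebraic integer has a conjugate of absolute value at least one, so we may assume that $1<\gamma<2$. By Theorem~\ref{th:gamma}, the conjugates of $\gamma$ are real and lie in $[-\gamma,\gamma]$. Kronecker's theorem then gives $\gamma=2\cos(2\pi/N)$ for an integer $N>6$. If $N$ were odd, the conjugate $-2\cos(\pi/N)$ would have larger absolute value. So $N=2n$ is even.

Let $q$ be as in Theorem~\ref{th:gamma}, and put $g=\gcd(n,q)$. Then $\gamma$ lies in the fields of $2n$th and of $2q$th roots of unity, and hence in the field of $2g$th roots of unity. So the fields of $2n$th and $2g$th roots of unity have the same real subfield $\bQ(\gamma)\ne\bQ$, and therefore the same degree. Since $2g$ is an even divisor of $2n$, this forces $n=g$. Thus $n$ is a power of $p$.
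\end{proof}

\begin{theorem}
Let $b_n$ be the number of indecomposable summands of $M^{\otimes n}$ outside $\fX$, counted with multiplicity. Then $\gamma_\fX(M)=\lim_{n\to\infty}\sqrt[n]{b_n}$.
\end{theorem}
\begin{proof}
Each indecomposable summand of $M^{\otimes n}$ is a summand of the restriction of an indecomposable summand of $V^{\otimes n}$. By Corollary~\ref{co:summands},
\[ b_n\le\dim\core_\fX(M^{\otimes n})\le e^{o(n)}b_n.\qedhere \]
\end{proof}

\section{Some open problems}

The proof of Theorem~\ref{th:theta} uses compactness and Noetherian induction, so it gives no explicit rate of growth. Nor have we bounded the power of $p$ in Theorem~\ref{th:gamma}.

\begin{question}
For a fixed reductive group, is $\log\dim T(\lambda)$ bounded by a power of $\log(2+\|\lambda\|)$, up to a constant factor?
\end{question}

\begin{question}
For a fixed finite group $G$, can the number $q$ in Theorem~\ref{th:gamma} be chosen independently of $M$ and $\fX$?
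\end{question}

\begin{thebibliography}{99}
\bibitem{B84} D.~J. Benson, \emph{Lambda and psi operations on Green rings}, J. Algebra \textbf{87} (1984), 360--367.
\bibitem{B} D.~J. Benson, \emph{Modular representation theory and commutative Banach algebras}, arXiv:2008.13155. Section numbers refer to the arXiv text.
\bibitem{BEO} D.~J. Benson, P.~Etingof and V.~Ostrik, \emph{New incompressible symmetric tensor categories in positive characteristic}, Duke Math. J. \textbf{172} (2023), 105--200.
\bibitem{BS} D.~J. Benson and P.~Symonds, \emph{The non-projective part of the tensor powers of a module}, J. London Math. Soc. \textbf{101} (2020), 828--856.
\bibitem{CP} J.~F. Carlson and C.~Peng, \emph{Relative projectivity and ideals in cohomology rings}, J. Algebra \textbf{183} (1996), 929--948.
\bibitem{CL} J.~Chuang and A.~Lazarev, \emph{Rank functions on triangulated categories}, J. Reine Angew. Math. \textbf{781} (2021), 127--164.
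\bibitem{C} K.~Coulembier, \emph{Monoidal abelian envelopes}, Compos. Math. \textbf{157} (2021), 1584--1609.
\bibitem{CEO} K.~Coulembier, P.~Etingof and V.~Ostrik, \emph{On Frobenius exact symmetric tensor categories}, Ann. of Math. \textbf{197} (2023), 1235--1279.
\bibitem{CEO2} K.~Coulembier, P.~Etingof and V.~Ostrik, \emph{Tensor ideals of abelian type and quantum groups}, arXiv:2511.08859.
\bibitem{CF} K.~Coulembier and J.~Flake, \emph{The Benson--Etingof--Ostrik conjecture for finite tensor categories}, arXiv:2610.04096.
\bibitem{COT} K.~Coulembier, V.~Ostrik and D.~Tubbenhauer, \emph{Growth rates of the number of indecomposable summands in tensor powers}, Algebr. Represent. Theory \textbf{27} (2024), 1033--1062.
\bibitem{DP} C.~De Concini and C.~Procesi, \emph{A characteristic free approach to invariant theory}, Adv. Math. \textbf{21} (1976), 330--354.
\bibitem{D} S.~Donkin, \emph{On tilting modules for algebraic groups}, Math. Z. \textbf{212} (1993), 39--60.
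\bibitem{Ja} J.~C. Jantzen, \emph{Representations of algebraic groups}, second ed., Amer. Math. Soc., 2003.
\bibitem{J} L.~T. Jensen, \emph{Correction of the Lusztig--Williamson billiards conjecture}, arXiv:2105.04665.
\bibitem{KL} M.~Kua and K.~J. Lim, \emph{Tensor product and the stable Green ring of the symmetric group algebra $F\mathfrak S_p$}, arXiv:2603.11533.
\bibitem{LW} G.~Lusztig and G.~Williamson, \emph{Billiards and tilting characters for $SL_3$}, SIGMA \textbf{14} (2018), 015.
\bibitem{M} C.~Meng, \emph{Asymptotic behavior of modular representations over abelian $p$-groups}, arXiv:2603.11592.
\bibitem{R} C.~M. Ringel, \emph{The category of modules with good filtrations over a quasi-hereditary algebra has almost split sequences}, Math. Z. \textbf{208} (1991), 209--223.
\bibitem{S} V.~Strassen, \emph{The asymptotic spectrum of tensors}, J. Reine Angew. Math. \textbf{384} (1988), 102--152.
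\bibitem{T} B.~Totaro, \emph{Projective resolutions of representations of $GL(n)$}, J. Reine Angew. Math. \textbf{482} (1997), 1--13.
\end{thebibliography}

\end{document}
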